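\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Embedded CMC hypersurfaces in all dimensions]{Rigidity and compactness of embedded CMC hypersurfaces in closed manifolds of all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complete embedded two-sided stable minimal hypersurface in a closed manifold of nonnegative Ricci curvature is totally geodesic and has vanishing normal Ricci curvature. The dimension is arbitrary, and we assume neither properness nor any bound on curvature or volume growth. If the Ricci curvature is positive, no such hypersurface exists, and every complete embedded two-sided CMC hypersurface of finite index is compact. These statements follow from a parabolicity theorem which only asks that the Jacobi operator be bounded from below.
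\end{abstract}
\maketitle

\section{Introduction}

Let $M^n$ be a two-sided hypersurface of constant mean curvature (CMC) in $(X^{n+1},g)$, with unit normal $\nu$, second fundamental form $A$ and mean curvature $H=\operatorname{tr}A$. The value $H=0$ is allowed. We call $M$ \emph{stable} if
\begin{equation}\label{stable}
\int_M q\psi^2\le\int_M|\nabla\psi|^2,\qquad q:=|A|^2+\Ric^X(\nu,\nu),
\end{equation}
for all $\psi\in C_c^\infty(M)$. For minimal $M$ and $\Ric^X\ge0$, stability is classically known to force $q\equiv0$ in two situations:
\begin{enumerate}
\item $M$ is closed and $n$ is arbitrary (Simons \cite{Simons});
\item $M$ is complete and $n=2$ (Schoen--Yau \cite{SY82}, see also \cite{FCS}).
\end{enumerate}

For complete hypersurfaces of dimension $n\ge3$, progress has come one dimension at a time and under stronger curvature hypotheses. Chodosh--Li--Stryker \cite{CLS} proved rigidity in $4$-manifolds of weakly bounded geometry with nonnegative sectional and uniformly positive scalar curvature. Hong--Yan \cite{HY} proved parabolicity and rigidity of stable CMC hypersurfaces in $5$- and $6$-manifolds, under nonnegative intermediate Ricci curvature and uniformly positive triRic curvature. The most recent result in this line is the following.

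\begin{theorem}[Hong--Wang \cite{HW4,HW5}]
Let $X$ be a complete manifold of dimension $4$ or $5$ with nonnegative sectional curvature and uniformly positive scalar curvature. Then $q\equiv0$ on every complete two-sided stable minimal immersed hypersurface of $X$.
\end{theorem}

A principal goal of these works is to exclude complete stable hypersurfaces from closed positively curved manifolds; see also \cite{CMR}, and \cite{Wang} for space forms of dimension at most seven. The proofs use $\mu$-bubbles, conformal changes or Bochner estimates for a Green function, and each of these tools restricts the dimension. Pointwise curvature estimates are limited as well: the stable Bernstein theorem holds up to $\bR^7$ \cite{HLW} and fails in $\bR^8$ \cite{HS}.

The related problem of do Carmo in Euclidean space shows the same pattern. A complete finite index hypersurface of $\bR^{n+1}$ with constant $H\ne0$ is compact if $n\le11$, by Nelli--Pontuale \cite{NP}. Niu \cite{Niu} removed the restriction on $n$ for \emph{properly} embedded hypersurfaces, after Ilias--Nelli--Soret \cite{INS} had done so under a curvature bound. In a closed manifold, however, properness is the same as compactness, so it is the very thing one has to prove.

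\subsection{Main results}
In this paper we settle the problem for embedded hypersurfaces of closed manifolds, in every dimension and under a hypothesis on the Ricci curvature alone.

Throughout, $n\ge2$ and hypersurfaces are smooth, connected and without boundary. \emph{Embedded} has its usual meaning in differential topology: the immersion is a homeomorphism onto its image. The image need not be closed.

\begin{definition}
The Jacobi operator of $M$ is \emph{bounded from below} if there is a constant $\Lambda\ge0$ such that
\begin{equation}\label{semibounded}
\int_M q\psi^2\le\int_M|\nabla\psi|^2+\Lambda\int_M\psi^2\qquad\text{for all }\psi\in C_c^\infty(M).
\end{equation}
\end{definition}

In a closed manifold, \eqref{semibounded} holds if $M$ has bounded curvature. It also holds if $M$ has finite Morse index. Indeed, $M$ is then stable outside a compact set $K$. Choose smooth $\xi_1,\xi_2$ with $\xi_1^2+\xi_2^2=1$, where $\xi_1$ has compact support and equals one near $K$. Applying \eqref{stable} to $\xi_2\psi$ gives \eqref{semibounded}.

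\begin{theorem}\label{main}
Let $(X^{n+1},g)$ be a closed Riemannian manifold. Let $M^n\subset X$ be a complete embedded two-sided hypersurface of constant mean curvature $H$ whose Jacobi operator is bounded from below.
\begin{enumerate}
\item If $\Ric^X+\frac1nH^2\ge0$, then $M$ is parabolic.
\item If $\Ric^X+\frac1nH^2>0$, then $M$ is compact.
\end{enumerate}
\end{theorem}

Closed manifolds count as parabolic. The first consequence extends Simons' theorem to complete hypersurfaces.

\begin{theorem}\label{rigidity}
Let $(X^{n+1},g)$ be closed, and let $M$ be a complete embedded two-sided stable CMC hypersurface with $\Ric^X+\frac1nH^2\ge0$. Then $M$ is umbilic and $\Ric^X(\nu,\nu)+\frac1nH^2\equiv0$ along $M$.

In particular, if $\Ric^X\ge0$, then $M$ is totally geodesic and $\Ric^X(\nu,\nu)\equiv0$. A closed manifold of positive Ricci curvature contains no complete embedded two-sided stable minimal hypersurface.
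\end{theorem}

\begin{corollary}\label{index}
In a closed manifold of positive Ricci curvature, every complete embedded two-sided CMC hypersurface of finite index is compact. In the round sphere $\bS^{n+1}$, such a hypersurface is a geodesic sphere if it is stable under volume preserving variations.
\end{corollary}

The conclusions of Theorems \ref{main}(1) and \ref{rigidity} are those of \cite{HY}. We need no restriction on $n$ and no assumption on sectional, bi-Ricci, triRic or scalar curvature. On the other hand, \cite{CLS,HY,HW4,HW5} allow immersions and noncompact ambient manifolds, and we do not. The examples in the Appendix show that Theorem \ref{rigidity} is false if either embeddedness or the compactness of $X$ is dropped. We do not decide whether complete two-sided stable minimal \emph{immersions} into round spheres of large dimension exist.

\subsection{Main ideas}
When $n\ge7$, the curvature of $M$ may be unbounded and the closure of $M$ need not be a lamination. There is no local area bound, so the regularity theories of Schoen--Simon \cite{SS} and Bellettini \cite{Bel} do not apply. We work instead with the intrinsic curvature scale $\rho$ of $M$. The proof has four steps.
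\begin{enumerate}
\item We show that a curvature of size $\rho(x)^{-1}$ is already attained on a small ball around $x$ (Theorem \ref{nondeg}). Together with the inequalities of Schoen--Yau \cite{SY76} and Schoen--Simon--Yau \cite{SSY}, this gives the Rellich inequality
\[
\int_M\rho^{-4}f^2\le C\int_M f^2+(\Delta f)^2 .
\]
The main point is to exclude thin necks leading to parts of $M$ about which nothing is known. We do this by an iteration that localizes the one-end argument of Cao--Shen--Zhu \cite{CSZ}.
\item We let $W$ be the normal distance to the next sheet of $M$, truncated at the scale $\rho$. It is integrable because $X$ has finite volume, and it satisfies
\[
\Delta W+qW\le C\rho^{-3}W^2 .
\]
Obtaining an integrable weight from disjoint normal segments is an idea of \cite{INS,Niu}. Niu's inequality for the inscribed radius has a favorable term proportional to $H$, which is missing for minimal hypersurfaces.
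\item The error $\rho^{-3}W^2$ is not small, and we do not know that it is integrable. It is, however, quadratic. We replace $W$ by its minimum with a function of size $\delta$ to which the Rellich inequality applies. The total error is then $o(\delta)$, while the main terms are of order $\delta$. A first use of this device shows that $M$ is stochastically complete.
\item Stochastic completeness lets us integrate over $M$ with no boundary term, and a second use of the same device proves Theorem \ref{main}.
\end{enumerate}

\subsection{Organization}
Section 2 collects the basic inequalities. Section 3 studies the curvature scale and proves the Rellich inequality; it does not use embeddedness. Section 4 introduces the gap function $W$ and proves stochastic completeness. Section 5 contains the proofs of the main results, and the Appendix gives examples.

\section{Preliminary}

From now on $X$ is closed, and $M\to X$ is a complete two-sided CMC immersion satisfying \eqref{semibounded}. We choose $\nu$ so that the mean curvature vector is $H\nu$ with $H\ge0$. Put
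\[
a=\Big|A-\frac Hn g\Big|,\qquad\text{so that}\qquad q=a^2+\frac1nH^2+\Ric^X(\nu,\nu).
\]
The distance $d$ and the balls $B_r(x)$ are intrinsic, and $|E|$ denotes the volume of $E\subset M$. Unless we say otherwise, the positive constants $c,C$ depend only on $X$, $H$ and $\Lambda$.

\subsection{Integral inequalities}
To work \emph{at scale} $\lambda\in(0,1]$ means to replace $g$ by $\lambda^{-2}g$. Set
\[
\gamma=1-\frac1{2n},\qquad \kappa=\frac n{n-1}.
\]

\begin{lemma}
At every scale $\lambda\in(0,1]$, with $C$ independent of $\lambda$, and for all $\psi\in W^{1,2}(M)$, we have
\begin{gather}
\int a^2\psi^2\le\int|\nabla\psi|^2+C\lambda^2\int\psi^2,\label{stab}\\
\Ric^M\ge-(\gamma a^2+C\lambda^2),\label{ric}\\
\tfrac12\Delta a^2+a^4\ge\big(1+\tfrac1n\big)|\nabla a|^2-C(1+a^3)\quad\text{a.e.},\label{simons}\\
\Big(\int|\psi|^{2\kappa}\Big)^{1/\kappa}\le C\int|\nabla\psi|^2+\psi^2.\label{sob}
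\end{gather}
\end{lemma}

\begin{proof}
Rescaling only improves the lower order terms in the first three inequalities, so we prove them for $\lambda=1$. Inequality \eqref{stab} follows from \eqref{semibounded} and completeness. Write $B=A-\frac Hng$. The Gauss equation and the bound $|Be|^2\le\frac{n-1}na^2$ for unit vectors $e$ give \eqref{ric}.

Inequality \eqref{simons} is obtained as in \cite{SSY}. Simons' identity reads $\Delta B=-a^2B+O(1+a^2)$. By the Codazzi equation, $\nabla B$ differs from a totally symmetric trace-free tensor by a bounded term. The refined Kato inequality for such tensors has constant $1+\frac2n$, so $|\nabla B|^2\ge(1+\frac1n)|\nabla a|^2-C$.

Finally, embed $X$ isometrically in some $\bR^N$. At every scale $\lambda\le1$, the mean curvature vector of $M$ in $\bR^N$ is bounded by $C$. The Michael--Simon inequality \cite{MS} applied to $\psi^2$ gives \eqref{sob}.
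\end{proof}

The next two lemmas also hold uniformly at all scales $\lambda\le1$.

\begin{lemma}
For compactly supported Lipschitz $\xi$ and $f\in W^{2,2}_{\rm loc}$,
\begin{gather}
\int a^4\xi^2\le C\int a^2|\nabla\xi|^2+\xi^2,\label{ssy}\\
\int\big|\nabla(\xi|\nabla f|)\big|^2\le C\int\xi^2(\Delta f)^2+(\xi^2+|\nabla\xi|^2)|\nabla f|^2.\label{cz}
\end{gather}
If $f,\Delta f\in L^2(M)$, then
\begin{equation}\label{rel0}
\int a^4f^2+a^2|\nabla f|^2+|\nabla f|^2+\big|\nabla|\nabla f|\big|^2\le C\int f^2+(\Delta f)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Multiplying \eqref{simons} by $\xi^2$ and integrating gives
\[
\int|\nabla(a\xi)|^2+\frac1n\int|\nabla a|^2\xi^2\le\int a^4\xi^2+a^2|\nabla\xi|^2+C(1+a^3)\xi^2 .
\]
By \eqref{stab} for $a\xi$, we get $\int|\nabla a|^2\xi^2\le C\int a^2|\nabla\xi|^2+(1+a^3)\xi^2$. Using \eqref{stab} for $a\xi$ again and absorbing the cubic term proves \eqref{ssy}.

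For the $1$-form $\omega=\xi\,df$, the Kato inequality, the Bochner formula, \eqref{ric} and \eqref{stab} give
\[
\int\big|\nabla|\omega|\big|^2\le\int|d\omega|^2+|d^*\omega|^2+\gamma\int\big|\nabla|\omega|\big|^2+C\int|\omega|^2 .
\]
Since $\gamma<1$, this proves \eqref{cz}.

If $f,\Delta f\in L^2$, completeness gives $\int|\nabla f|^2\le\|f\|_2\|\Delta f\|_2$. Let $\xi\to1$ in \eqref{cz} to bound $\nabla|\nabla f|$ in $L^2$. Then \eqref{stab} bounds $af$ and $a|\nabla f|$ in $L^2$. Finally apply \eqref{ssy} to $\xi f$, which is allowed by approximation, and let $\xi\to1$.
\end{proof}

We also need the monotonicity formula, in a form that does not require properness.

\begin{lemma}\label{mono}
Let $f$ be smooth, with $f,\Delta f\in L^2(M)$ and $f\Delta f\ge-Kf^2$ for some $K\ge0$. Then
\[
\int_{B_s(y)}f^2\le C_K\,s^n\int_Mf^2\qquad\text{for all }y\in M,\ s\le1 .
\]
\end{lemma}

\begin{proof}
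Let $r$ be the distance to $y$ in $\bR^N$. Let $\beta$ be smooth and nonincreasing, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For $s\le2$ put
\[
I(s)=\int f^2\beta(r/s),\qquad \Gamma=\int_r^\infty\tau\beta(\tau/s)\,d\tau .
\]
Then $0\le\Gamma\le s^2\beta(r/s)$, and on $M$ we have $\Delta\Gamma\le-(n-Cs)\beta(r/s)-\frac rs\beta'(r/s)$. The quantities $\Gamma,\nabla\Gamma,\Delta\Gamma$ are bounded, and $f^2,\nabla f^2,\Delta f^2$ are integrable. By completeness we may therefore integrate by parts:
\[
-2Ks^2I\le\int\Gamma\Delta f^2=\int f^2\Delta\Gamma\le-(n-Cs)I+sI' .
\]
Hence $e^{C_Ks}s^{-n}I(s)$ is nondecreasing.
\end{proof}

\subsection{The curvature scale}\label{scale}
Fix a small $r_*\in(0,1]$ and define
\[
\rho(x)=\sup\{r\in(0,r_*]:\ a\le r^{-1}\text{ on }B_r(x)\}.
\]
This function is positive and $1$-Lipschitz. Let $E(z,t)=\exp^X_z(t\nu(z))$. By interior estimates for the CMC equation, we can fix $r_*$ and $\sigma\in(0,\frac1{100})$ so that the following hold at scale $\rho(x)$, for every $x\in M$.
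\begin{itemize}
\item $B_{20\sigma}(x)$ is a geodesic normal ball. In ambient normal coordinates it is a graph with small gradient, and its derivatives of each order are bounded independently of $x$.
\item $E$ embeds $B_{20\sigma}(x)\times(-\sigma,\sigma)$, with Jacobian at least $\frac12$. The image of $B_\sigma(x)\times(-\sigma,\sigma)$ contains the ambient ball of radius $\sigma/2$ about $x$.
\end{itemize}
We write $D(x)=B_{\sigma\rho(x)}(x)$.

Fix a Whitney cover. That is, choose points $x_k$, with $\rho_k=\rho(x_k)$, such that the balls $B_{\sigma\rho_k/2}(x_k)$ cover $M$ and the balls $B_{10\sigma\rho_k}(x_k)$ have bounded overlap. Let $\theta_k$ be a partition of unity subordinate to the $D(x_k)$, with $|\nabla^j\theta_k|\le C\rho_k^{-j}$ for $j=1,2$. If $h$ is $1$-Lipschitz, then $\tilde h=\sum h(x_k)\theta_k$ satisfies
\[
|\tilde h-h|\le2\sigma\rho,\qquad|\nabla\tilde h|\le C,\qquad|\nabla^2\tilde h|\le C\rho^{-1}.
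\]
Taking $h=\rho$ gives a smooth function $\tilde\rho$ comparable to $\rho$. Taking $h=d(o,\cdot)$ gives cutoffs $\eta_L\in C_c^\infty(M)$, $L\ge1$, with
\begin{equation}\label{cutoff}
0\le\eta_L\le1,\qquad\eta_L\to1\text{ as }L\to\infty,\qquad|\nabla\eta_L|\le\frac CL,\qquad|\Delta\eta_L|\le\frac C{L\rho}.
\end{equation}

\subsection{Some standard facts}\label{standard}
The resolvent $\mR=(1-\Delta)^{-1}$ is symmetric, preserves positivity, and is a contraction on $L^1$, $L^2$ and $L^\infty$. The manifold $M$ is \emph{stochastically complete} if $\mR1=1$. It is \emph{parabolic} if it has no positive Green function. In that case there are compactly supported functions which tend to $1$ and whose Dirichlet energies tend to $0$. See \cite{Gri} for these notions.

Differential inequalities are understood in the sense of distributions. Suppose that $u_1,u_2$ are locally Lipschitz and $\Delta u_i\le h_i$, with $h_i$ locally bounded. Then Kato's inequality states that
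\begin{equation}\label{kato}
\Delta\min(u_1,u_2)\le h_1\one_{\{u_1\le u_2\}}+h_2\one_{\{u_1>u_2\}} .
\end{equation}

Finally, suppose that $0\le y_{j+1}\le CK^jy_j^{1+\beta}$ with $K>1$ and $\beta>0$. If $y_0$ is small enough, induction gives $y_j\le K^{-j/\beta}y_0$.

\section{Curvature scale and the Rellich inequality}

\subsection{Absence of thin necks}
The two lemmas of this subsection hold uniformly at all scales $\lambda\le1$. We write $B_r=B_r(y)$ for a fixed point $y$. The first proof alternates smoothing and truncation, in the manner of threshold dynamics \cite{MBO}.

\begin{lemma}\label{neck}
There are $e_*>0$ and $C$ with the following property. Let $\varphi\in W^{1,2}(B_8)$ satisfy $0\le\varphi\le1$ and
\[
e:=\int_{B_8}|\nabla\varphi|^2+\big|\{0<\varphi<1\}\big|\le e_* .
\]
Then either $\int_{B_6}\varphi^2\le Ce$ or $\int_{B_6}(1-\varphi)^2\le Ce$.
\end{lemma}

\begin{proof}
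Let $U_j=B_{6+2^{1-j}}$ and $\varphi_0=\varphi$. We construct functions $\varphi_j:U_j\to[0,1]$ inductively, and set
\[
e_j=\int_{U_j}|\nabla\varphi_j|^2+\big|\{0<\varphi_j<1\}\big| .
\]
Given $\varphi_j$, let $h\in W_0^{1,2}(U_j)$ solve
\[
\int\langle\nabla h,\nabla\psi\rangle+h\psi=\int\langle\nabla\varphi_j,\nabla\psi\rangle\qquad\text{for all }\psi\in W^{1,2}_0(U_j).
\]
Then $\int|\nabla h|^2+h^2\le e_j$. The function $f=\varphi_j-h$ satisfies $\Delta f=-h$ and $\int_{U_j}|\nabla f|^2\le4e_j$. Let $\xi$ be a cutoff supported in $U_j$, equal to one on $U_{j+1}$, with $|\nabla\xi|\le C2^j$. By \eqref{cz} and \eqref{sob},
\[
\Big(\int_{U_{j+1}}|\nabla f|^{2\kappa}\Big)^{1/\kappa}\le C4^je_j .
\]

Define $\varphi_{j+1}=\min\{1,(3f-1)_+\}$ on $U_{j+1}$. The set $Z_j=\{0<\varphi_j<1\}\cup\{|h|\ge\frac13\}$ has volume at most $10e_j$. Outside it, $\varphi_{j+1}=\varphi_j\in\{0,1\}$. H\"older's inequality therefore gives
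\[
\int_{U_{j+1}}|\nabla\varphi_{j+1}|^2\le9\int_{Z_j\cap U_{j+1}}|\nabla f|^2\le C4^je_j^{1+1/n}.
\]
The function $\dist(f,\{0,1\})$ is at most $\one_{\{0<\varphi_j<1\}}+|h|$, and it exceeds $\frac13$ on $\{0<\varphi_{j+1}<1\}$. Applying \eqref{sob} to its product with $\xi$ gives
\[
\big|\{0<\varphi_{j+1}<1\}\big|\le(C4^je_j)^\kappa .
\]

Thus $e_{j+1}\le C16^je_j^{1+1/n}$ as long as $e_j\le1$. For small $e_*$ it follows that $e_j\le16^{-j}e$. Since $\int_{B_6}(\varphi_{j+1}-\varphi_j)^2\le10e_j$, the functions $\varphi_j$ converge in $L^2(B_6)$, and the limit is within $C\sqrt e$ of $\varphi$. The limit has zero gradient and takes values in $\{0,1\}$. It is constant because $B_6$ is connected.
\end{proof}

The next proof is a De Giorgi iteration for $a$. Iterations of this kind were applied to stable hypersurfaces by Bellettini \cite{Bel}.

\begin{lemma}\label{epsreg}
For each $\theta\in(0,1)$ there is $\varepsilon>0$ with the following property. Suppose that a Lipschitz function $\varphi:B_8\to[0,1]$ satisfies
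\begin{gather*}
|B_6\cap\{\varphi=1\}|\ge\theta,\qquad|\{\varphi>0\}|\le\theta^{-1},\\
\int_{B_8}\big(|\nabla\varphi|^2+a^2\varphi^2\big)+\big|\{0<\varphi<1\}\big|\le\varepsilon .
\end{gather*}
Then $a\le\frac14$ on $B_2$.
\end{lemma}

\begin{proof}
For small $\varepsilon$, Lemma \ref{neck} gives $\int_{B_6}(1-\varphi)^2\le C\varepsilon$. Hence $|B_6|\le C/\theta$. Applying \eqref{stab} to $1-\varphi$ times a cutoff, and using the bound on $\int a^2\varphi^2$, we get $\int_{B_5}a^2\le C\varepsilon$. By \eqref{ssy}, $\int_{B_4}a^4\le C/\theta$. Therefore
\begin{equation}\label{start}
\int_{B_4}a^3\le C(\varepsilon/\theta)^{1/2}.
\end{equation}

Put
\[
k_j=\tfrac14-2^{-j-3},\qquad U_j=B_{2+2^{1-j}},\qquad Z_j=U_j\cap\{a>k_j\},\qquad Y_j=\int_{Z_j}a^3 .
\]
Let $\xi$ be supported in $U_j$, equal to one on $U_{j+1}$, with $|\nabla\xi|\le C2^j$. Let $w=(a-k_j)_+$. Where $a\ge\frac18$, inequality \eqref{simons} gives
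\[
\Delta a\ge-a^3+\frac{|\nabla a|^2}{na}-Ca^2 .
\]
Multiply by $w\xi^2$, and use $a^3w=a^2w^2+k_ja^2w$. This gives
\[
\int|\nabla(w\xi)|^2+\frac1n\int\frac wa|\nabla a|^2\xi^2\le\int a^2w^2\xi^2+C4^jY_j .
\]
By \eqref{stab}, we conclude that $\int\frac wa|\nabla a|^2\xi^2\le C4^jY_j$.

Let $v=(a-\frac12(k_j+k_{j+1}))_+$. On $\{v>0\}$ we have $w/a\ge c2^{-j}$, so
\[
\int|\nabla(v\xi)|^2+(v\xi)^2\le C8^jY_j .
\]
On $Z_{j+1}$ we have $v\xi\ge c2^{-j}a$. Hence \eqref{stab} and \eqref{sob} yield
\[
\int_{Z_{j+1}}a^4+|Z_{j+1}|^{1/\kappa}\le C32^jY_j .
\]
By H\"older's inequality, $Y_{j+1}\le(C32^jY_j)^{(3+\kappa)/4}$. The exponent is greater than one, so \eqref{start} implies $Y_j\to0$ when $\varepsilon$ is small.
\end{proof}

\subsection{The curvature scale is attained nearby}
A priori, $\rho(x)$ could be small only because of high curvature near $\partial B_{\rho(x)}(x)$, with $M$ almost flat around $x$. We now rule this out.

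\begin{theorem}\label{nondeg}
There are $r_0,c>0$ such that $\sup_{D(x)}a\ge c\rho(x)^{-1}$ whenever $\rho(x)<r_0$.
\end{theorem}

\begin{proof}
Suppose not. Then there are points $x_i$, on hypersurfaces with the same data $X,H,\Lambda$, such that $\lambda_i=\rho(x_i)\to0$ and $\lambda_i\sup_{D(x_i)}a\to0$. We work at scale $\lambda_i$, rescale $\rho$ accordingly, and usually omit the index $i$. Thus
\[
\rho(x_i)=1,\qquad\sup_{D(x_i)}a\to0 .
\]
We will show that $\sup_{B_2(x_i)}a\to0$, which contradicts $\rho(x_i)=1$.

Choose a smooth $b$ with $0\le b\le1$, supported in $B_{\sigma/2}(x_i)$, equal to one on $B_{\sigma/4}(x_i)$, and with uniformly bounded derivatives. Let $f=\mR b$. Then
\[
\Delta f=f-b,\qquad0<f\le1,\qquad\int f\le C .
\]
Comparison with the Dirichlet problem on $B_{2\sigma}(x_i)$ shows that $f\ge c_0>0$ on $D(x_i)$. The Harnack inequality and interior estimates give
\begin{equation}\label{harnack}
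|\nabla f|\le\frac{Cf}{\min(\rho,1)}\qquad\text{on }M .
\end{equation}
Since $b\le f/c_0$, Lemma \ref{mono} applies. For $s\le1$ and $t>0$ it gives
\begin{equation}\label{area}
\int_{B_s(y)}f^2\le Cs^n,\qquad|B_s(y)\cap\{f>t\}|\le Ct^{-2}s^n .
\end{equation}
Put $Q=|\nabla f|^2+a^2f^2$. Since $\kappa\le2$ and $f\le1$, inequalities \eqref{rel0} and \eqref{sob} give
\begin{equation}\label{higher}
\int Q^\kappa\le C .
\end{equation}
Below, $t\in(0,c_0)$. Constants with subscript $t$ may depend on $t$, but not on $i$ or $s$.

\smallskip
\emph{Step 1: there are $c_1,\varepsilon_t>0$ such that, if $f(y)>t$ and $s=\rho(y)\le\frac1{32}$, then}
\begin{equation}\label{energy}
\int_{B_{8s}(y)\cap\{f>c_1t\}}Q\ge\varepsilon_ts^{n-2}.
\end{equation}
By \eqref{harnack}, we can choose $c_1$ so that $f\ge2c_1t$ on $D(y)$. Rescale once more so that $s=1$, and divide $[c_1t,2c_1t]$ into $J$ equal intervals. By \eqref{area}, one of them, say $(t_1,t_2)$, satisfies
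\[
|B_8(y)\cap\{t_1<f<t_2\}|\le\frac C{Jt^2}.
\]
Let $\varphi=\min\{1,(f-t_1)_+/(t_2-t_1)\}$. The first two hypotheses of Lemma \ref{epsreg} hold with $\theta=ct^2$. Moreover
\[
|\nabla\varphi|^2+a^2\varphi^2\le CJ^2t^{-2}Q\,\one_{\{f>c_1t\}} .
\]
Choose $J$ large and then $\varepsilon_t$ small. If \eqref{energy} failed, Lemma \ref{epsreg} would give $a\le\frac14$ on $B_2(y)$. This contradicts $\rho(y)=1$.

\smallskip
\emph{Step 2: for $s\le\frac1{64}$,}
\begin{equation}\label{small}
|\{\rho\le2s,\ f>t\}|\le C_ts^{2\kappa}.
\end{equation}
Take a maximal $32s$-separated subset of $\{s<\rho\le2s,\ f>t\}$. For each of its points $y$, the bounds \eqref{energy} and \eqref{area} and H\"older's inequality give $\int_{B_{16s}(y)}Q^\kappa\ge c_ts^{n-2\kappa}$. By \eqref{higher}, there are at most $C_ts^{2\kappa-n}$ such points. Applying \eqref{area} to the balls $B_{32s}(y)$, we find $|\{s<\rho\le2s,\ f>t\}|\le C_ts^{2\kappa}$. Now sum over dyadic scales.

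\smallskip
\emph{Step 3: $\int a^2f^2\to0$ as $i\to\infty$.}
Fix $t$ and $s\le\frac1{64}$. Let $\Omega$ be the component of $\{\rho>s,\ f>t\}$ that contains $D(x_i)$. For $y\in\Omega$, the ball $B_{\sigma s}(y)$ is a graph with bounds independent of $i$, and $f\ge ct$ on it. Since $\int f\le C$, the cardinality of a maximal $\frac14\sigma s$-separated subset of $\Omega$ is bounded independently of $i$. Hence every point of $\Omega$ is joined to $x_i$ by a chain of boundedly many balls $B_{\sigma s}(y)$, with consecutive centers at most $\frac12\sigma s$ apart.

After passing to a subsequence, the balls of such a chain converge smoothly to minimal graphs in $\bR^{n+1}$. The first limit is flat. By real analyticity, so are all the others. Therefore
\begin{equation}\label{flat}
\sup_\Omega a\to0\qquad\text{for fixed }s,t .
\end{equation}

Let $\chi=\min\{1,(\rho/s-1)_+\}$ and $\psi=(f-t)_+\chi\one_{M\setminus\Omega}$. The product $(f-t)_+\chi$ vanishes on $\partial\Omega$, so $\psi\in W^{1,2}(M)$. Outside $\Omega$ we have $\Delta f=f$. Testing this equation with $\psi\chi$ and using \eqref{small}, we obtain
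\[
\int|\nabla\psi|^2+\psi^2\le\int(f-t)_+^2|\nabla\chi|^2\le C_ts^{2\kappa-2}.
\]
By \eqref{stab}, the integral of $a^2f^2$ over $\{\rho>2s,\ f>2t\}\setminus\Omega$ is at most $C_ts^{2\kappa-2}$. By \eqref{rel0}, \eqref{small} and the Cauchy--Schwarz inequality, its integral over $\{\rho\le2s,\ f>t\}$ is at most $C_ts^\kappa$. Finally, with $f_t=\min(f,2t)$,
\[
\int_{\{f\le2t\}}a^2f^2\le C\int|\nabla f_t|^2+f_t^2\le C\int bf_t\le Ct .
\]
Together with \eqref{flat}, these bounds give
\[
\limsup_{i\to\infty}\int a^2f^2\le C_t(s^{2\kappa-2}+s^\kappa)+Ct .
\]
Let $s\to0$ and then $t\to0$.

\smallskip
\emph{Step 4: a gradient estimate.}
By \eqref{harnack}, there is a constant $K$ such that $v=(|\nabla f|-Kf)_+$ vanishes on $D(x_i)$. By \eqref{rel0}, $v$ is bounded in $W^{1,2}(M)$. On $\{v>0\}$ we have $\Delta f=f$, so the Bochner formula and \eqref{ric} give
\[
\Delta v\ge v-(\gamma a^2+C\lambda_i^2)(v+Kf).
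\]
Multiply by $v$, and use $\gamma Kfv\le(1-\gamma)v^2+Cf^2$. We obtain
\[
\int|\nabla v|^2+v^2\le\int a^2v^2+C\int a^2f^2+C\lambda_i^2 .
\]
By \eqref{stab} and Step 3, it follows that $\int v^2\to0$.

\smallskip
\emph{Step 5: conclusion.}
Fix $t=\frac12c_0e^{-2K}$. Steps 3 and 4 and \eqref{area} show that
\[
\int_{B_{8s}(y)}Q\le Cs^n+o(1)
\]
uniformly in $y$. Fix $s\le\frac1{64}$ with $Cs^2<\varepsilon_t$. By Step 1, for large $i$ no point of $\{f>t\}$ has $\rho=s$. Thus $\Omega$ is a whole component of $\{f>t\}$.

On the balls $B_{\sigma s}(y)$, $y\in\Omega$, the functions $v$ are uniformly Lipschitz. Hence Step 4 gives $\sup_\Omega v\to0$. Along a unit speed geodesic from $x_i$ of length at most $2$, we then have $f'\ge-Kf-o(1)$ for as long as the geodesic stays in $\Omega$. So $f\ge2t-o(1)$ there, and the geodesic cannot leave $\Omega$. Thus $B_2(x_i)\subset\Omega$, and \eqref{flat} gives the contradiction.
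\end{proof}

Since $|\nabla a|\le C\rho(x)^{-2}$ on $B_{2\sigma\rho(x)}(x)$, Theorem \ref{nondeg} provides $\tau\in(0,\sigma)$ with the following property:
\begin{equation}\label{ball}
\text{if }\rho_k<r_0,\text{ there is }z_k\in D(x_k)\text{ with }a\ge c\rho_k^{-1}\text{ on }B_{\tau\rho_k}(z_k).
\end{equation}

\subsection{Two consequences}
We return to the original metric.

\begin{theorem}[Rellich inequality]\label{rellich}
If $f,\Delta f\in L^2(M)$, then
\[
\int\rho^{-4}f^2\le C\int f^2+(\Delta f)^2 .
\]
In particular, $\|\rho^{-2}\mR h\|_2\le C\|h\|_2$ for all $h\in L^2(M)$.
\end{theorem}

\begin{proof}
Let $\rho_k<r_0$ and $U=B_{2\sigma\rho_k}(x_k)$. The Poincar\'e inequality and \eqref{ball} give, for $u\in W^{1,2}(U)$ and $m=1,2$,
\[
\int_Uu^2\le C\rho_k^{2m}\int_Ua^{2m}u^2+C\rho_k^2\int_U|\nabla u|^2 .
\]
Apply this with $(u,m)=(f,2)$ and then with $(u,m)=(|\nabla f|,1)$. We get
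\[
\rho_k^{-4}\int_Uf^2\le C\int_Ua^4f^2+a^2|\nabla f|^2+\big|\nabla|\nabla f|\big|^2 .
\]
Sum over $k$ and use \eqref{rel0}. On the remaining balls of the cover, $\rho^{-4}$ is bounded.
\end{proof}

\begin{lemma}\label{weight}
For each $\alpha\in(0,1]$ there is a smooth function $\Phi$ on $M$ such that
\[
c\le\Phi\le C\rho^{-1},\qquad|\nabla\Phi|\le C\rho^{-1}\Phi,\qquad\Delta\Phi+\alpha a^2\Phi\ge(c\rho^{-2}-C)\Phi .
\]
Here $c$ and $C$ may depend on $\alpha$.
\end{lemma}

\begin{proof}
For $\rho_k<r_0$, let $s=d(z_k,\cdot)^2/(4\sigma\rho_k)^2$ and $v_k=\beta(s)$. Here $\beta(s)=\exp(-m/(1-s))$ for $s<1$ and $\beta(s)=0$ for $s\ge1$. On $\{s<1\}$ we have $|\nabla s|^2\ge cs\rho_k^{-2}$ and $|\Delta s|\le C\rho_k^{-2}$. Also $\beta''\ge(m-2)|\beta'|$.

For a large fixed $m$, it follows that $\Delta v_k\ge c\rho_k^{-2}\one_{D(x_k)}$ outside $B_{\tau\rho_k}(z_k)$. Inside that ball, $\Delta v_k\ge-C\rho_k^{-2}$. By \eqref{ball} and bounded overlap, the sum $v=\sum v_k$ satisfies
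\[
0\le v\le C,\qquad|\nabla v|\le C\rho^{-1},\qquad\Delta v+C_1a^2\ge c\rho^{-2}-C
\]
for some constant $C_1$. Set $\Phi=\tilde\rho^{-p}\exp(\alpha v/C_1)$. We have $\Delta\Phi\ge\Phi\Delta\log\Phi$ and $|\Delta\log\tilde\rho|\le C\rho^{-2}$. Hence any sufficiently small $p\in(0,1)$ works.
\end{proof}

\section{The gap between sheets}

In this section and the next, $M$ is also embedded and $\Ric^X+\frac1nH^2\ge0$. In particular $q\ge a^2$.

\subsection{Nearby sheets}
We first need a one-sided curvature estimate. It plays the role that the estimate of Colding--Minicozzi \cite{CM} plays for embedded minimal disks in $3$-manifolds.

\begin{lemma}\label{onesided}
There is $c>0$ such that $\rho(y)\ge c\rho(x)$ whenever $x,y\in M$ and $\dist_X(x,y)\le c\rho(x)$.
\end{lemma}

\begin{proof}
Otherwise there are $x_i,y_i$ such that, at scale $\rho(x_i)$, both $\dist_X(x_i,y_i)$ and $\rho(y_i)$ tend to zero. On the ambient ball of radius $\sigma/2$ about $x_i$, let $h$ be the height over $D(x_i)$, defined by $h(E(z,t))=t$. It has unit gradient and bounded Hessian.

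For large $i$, the compact set $\overline{B_{\sigma/4}(y_i)}$ lies in that ambient ball. We have $\rho<\frac12$ on this set and $\rho>\frac12$ on $D(x_i)$, so the two are disjoint. Since $M$ is embedded, $h$ does not vanish on $\overline{B_{\sigma/4}(y_i)}$. Changing its sign if necessary, we may assume $h>0$ there.

Put $\epsilon_i=h(y_i)^{1/2}\to0$, and let $p_i$ minimize $h+\epsilon_id(y_i,\cdot)$ on $\overline{B_{\sigma/4}(y_i)}$. Then $d(y_i,p_i)\le\epsilon_i$, so $\rho(p_i)\to0$. Moreover
\[
h\ge h(p_i)-\epsilon_i\,d(p_i,\cdot)\qquad\text{on }D(p_i).
\]
Now pass to the scale $\rho(p_i)$. A subsequence of the disks $D(p_i)$ converges smoothly to a minimal graph which lies in a closed half-space and touches its boundary at an interior point. This graph is flat by the maximum principle, which contradicts Theorem \ref{nondeg}.
\end{proof}

\begin{lemma}\label{graph}
There are $\epsilon_1,\sigma_1\in(0,\sigma)$ with the following property. Suppose that $E(x,t)\in M$ and $0<t\le\epsilon_1\rho(x)$. Then there is a smooth function $u$ on $B_{\sigma_1\rho(x)}(x)$ such that $u(x)=t$, $E(z,u(z))\in M$ for all $z$, and
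\[
ct\le u\le Ct,\qquad|\nabla u|\le C,\qquad\Delta u+qu\le C\rho^{-3}u^2 .
\]
\end{lemma}

\begin{proof}
Work at scale $\rho(x)$. Let $y=E(x,t)$, and let $h$ be the height over $D(x)$. By Lemma \ref{onesided}, an intrinsic ball $U$ about $y$ of small fixed radius has uniformly bounded geometry. It does not meet $D(x)$. Otherwise $y\in B_{2\sigma}(x)$ and $E(y,0)=E(x,t)$, contrary to the choice of $\sigma$.

Thus $h|_U$ is positive and has bounded Hessian, and $h(y)=t$. It follows that $|\nabla(h|_U)|(y)\le C\sqrt t$. If $\epsilon_1$ and $\sigma_1$ are small, a neighborhood of $y$ in $U$ is therefore the normal graph of a function $u>0$ over $B_{2\sigma_1}(x)$, with uniformly bounded derivatives.

Let $\mathcal H[u]$ be the mean curvature of this graph with respect to the upward normal. It equals $H$ or $-H$, while $\mathcal H[0]=H$. Hence
\[
\mathcal Lu:=\mathcal H[u]-\mathcal H[0]=-k,\qquad k\in\{0,2H\},
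\]
where $\mathcal L$ is a linear uniformly elliptic operator with uniformly smooth coefficients. We may assume that $\sigma_1$ is so small that $\mathcal L$ satisfies the maximum principle on $B_{2\sigma_1}(x)$. Comparison with the solution of $\mathcal Lv=-k$ with zero boundary values gives $k\le Cu(x)=Ct$. The Harnack inequality, applied to $u-v\ge0$, and the Schauder estimates now give $u\ge ct$ and $\|u\|_{C^2}\le Ct$ on $B_{\sigma_1}(x)$.

The linearization of $\mathcal H$ at zero is $\Delta+q$. Therefore $\Delta u+qu\le-k+Ct^2\le Cu^2$.
\end{proof}

\subsection{The gap function}
With the convention $\inf\emptyset=\infty$, define
\[
W(x)=\min\Big\{\tfrac12\epsilon_1\tilde\rho(x),\ \inf\{t>0:\ E(x,t)\in M\}\Big\}.
\]

\begin{proposition}\label{gap}
The function $W$ is positive and locally Lipschitz, and
\begin{equation}\label{Wineq}
\Delta W+qW\le C\rho^{-3}W^2,\qquad\int_MW\le C\Vol(X).
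\end{equation}
\end{proposition}

\begin{proof}
Since $M$ is embedded, some ambient neighborhood of $x$ meets $M$ only inside $D(x)$. Hence $W(x)>0$.

Fix $x$ and let $U=B_{\sigma_1\rho(x)/4}(x)$. Consider the family consisting of $\frac12\epsilon_1\tilde\rho$ and of all the functions $u$ that Lemma \ref{graph} provides at points of $U$. Each member is defined on $U$ and is at least $W$ there, and $W$ is the infimum of the family. The members are uniformly Lipschitz and satisfy $\sup_Uu\le C\inf_Uu$. So $W$ is Lipschitz on $U$, and
\begin{equation}\label{Wharnack}
\sup_UW\le C\inf_UW .
\end{equation}
Each member satisfies $\Delta u+qu\le C\rho^{-3}u^2$. For $\frac12\epsilon_1\tilde\rho$ this holds after enlarging $C$, because $|\Delta\tilde\rho|+q\tilde\rho\le C\rho^{-1}$. By \eqref{kato}, the inequality passes to finite minima. By equicontinuity, $W$ is a uniform limit of such minima. This proves the first inequality in \eqref{Wineq}.

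For the second, we claim that $E$ is injective on $\{(x,t):0<t<\mu W(x)\}$ for a small constant $\mu$. Suppose that two such pairs satisfy $E(x,t)=E(y,t')$, with $W(y)\le W(x)$. The normal segment from $y$ to this point stays in the tube over $U$, and $y=E(z,s)$ with $z\in U$ and $|s|\le2\mu W(x)$.

If $s>0$, then $W(z)\le2\mu W(x)$, which contradicts \eqref{Wharnack} for small $\mu$. If $s<0$, the segment passes from negative to positive height. It therefore meets $U\subset M$ at a time in $(0,t')$, which contradicts $t'<W(y)$. Hence $y\in U$, and then $(y,t')=(x,t)$ by the choice of $\sigma$. This proves the claim. Since the Jacobian of $E$ is at least $\frac12$, we get $\frac\mu2\int W\le\Vol(X)$.
\end{proof}

\subsection{Stochastic completeness}
Fix a nonzero function $b\in C_c^\infty(M)$ with $b\ge0$. From now on, constants may also depend on $M$ and $b$.

\begin{proposition}\label{stoch}
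$M$ is stochastically complete.
\end{proposition}

\begin{proof}
Let $G_0=\mR b$. By \eqref{rel0}, the positive operator $h\mapsto a^2\mR h$ is bounded on $L^2$. Choose $\alpha\in(0,1]$ so small that $h=\sum_{k\ge0}(\alpha a^2\mR)^kb$ converges in $L^2$, and put $G=\mR h$. Then $G$ is smooth, and by Theorem \ref{rellich},
\[
G\ge G_0,\qquad\Delta G+\alpha a^2G=G-b,\qquad\int\rho^{-4}G^2<\infty .
\]
Let $F=\min(W,G)$. By \eqref{kato}, \eqref{Wineq} and $q\ge a^2$,
\begin{equation}\label{Fineq}
\Delta F+(\alpha a^2-1)F\le C\rho^{-3}G^2 .
\end{equation}

We first show that
\begin{equation}\label{Fint}
\int\rho^{-2}F<\infty .
\end{equation}
Take $\Phi$ from Lemma \ref{weight} and $\eta=\eta_L$ from \eqref{cutoff}, and write $\zeta=\eta/\rho$. Then
\[
(\Delta+\alpha a^2-1)(\Phi\eta^3)\ge\Phi\eta\,(c\zeta^2-C\zeta-C).
\]
Where $\zeta$ is large, the bracket is at least $\frac c2\zeta^2$. Where $\zeta$ is bounded, so is $\Phi\eta\le C\zeta$. Hence, with constants independent of $L$,
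\[
(\Delta+\alpha a^2-1)(\Phi\eta^3)\ge c\rho^{-2}\eta^3-C .
\]
Testing \eqref{Fineq} with $\Phi\eta^3$ now gives
\[
c\int\rho^{-2}\eta^3F\le C\int W+C\int\rho^{-4}G^2<\infty .
\]
Letting $L\to\infty$ proves \eqref{Fint}.

Next let $\delta\in(0,1)$ be so small that $\delta G_0<W$ on the support of $b$. The function $F_\delta=\min(W,\delta G_0)$ is at most $F$, and by \eqref{kato} it satisfies
\[
\Delta F_\delta\le\delta G_0-\delta b+C\delta^2\rho^{-3}G_0^2 .
\]
Test this with $\eta_L$. By \eqref{cutoff} and \eqref{Fint}, $\int F_\delta\Delta\eta_L\to0$. Therefore
\[
\delta\int b\le\delta\int G_0+C\delta^2 .
\]
Divide by $\delta$ and let $\delta\to0$. We obtain $\int b\le\int\mR b=\int b\,\mR1$. So the nonnegative function $1-\mR1$ vanishes somewhere. It solves $\Delta v=v$, and hence vanishes identically by the strong maximum principle.
\end{proof}

\section{Proof of main results}

Both parts of Theorem \ref{main} come from the following lemma. Its point is that the factor $\rho^{-3}$ does not appear in the conclusion.

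\begin{lemma}\label{flux}
Let $F$ be locally Lipschitz and $m$ measurable, with
\[
0\le m\le F\le W,\qquad\Delta F\le C_0\rho^{-3}F^2-m .
\]
Then $\int m\le CC_0\int F^2$.
\end{lemma}

\begin{proof}
Since $W\in L^1\cap L^\infty$, the function $f=\mR F$ is $C^1$, and $\Delta f=f-F$. Put $\hat F=\min(F,2f)$. On $\{F\le2f\}$ we have $F^2\le4f^2$. On $\{F>2f\}$ we have $\Delta(2f)=2f-2F\le-F\le-m$. So \eqref{kato} gives
\[
\Delta\hat F\le h:=4C_0\rho^{-3}f^2-m .
\]
By Theorem \ref{rellich}, $\int\rho^{-3}f^2\le C\int F^2$. In particular $h\in L^1$, and it remains to show that $\int h\ge0$.

This is clear if $M$ is closed. Otherwise exhaust $M$ by smooth bounded domains $\Omega_j$. Let $\psi_j$ solve $(1-\Delta)\psi_j=1$ in $\Omega_j$ with zero boundary values, and extend it by zero. By Proposition \ref{stoch}, $0\le\psi_j\uparrow\mR1=1$. The outward normal derivative of $\psi_j$ on $\partial\Omega_j$ is nonpositive, so
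\[
\int h\psi_j\ge-\int\langle\nabla\hat F,\nabla\psi_j\rangle\ge\int_{\Omega_j}\hat F\Delta\psi_j=-\int_{\Omega_j}\hat F(1-\psi_j).
\]
The right side tends to zero because $\hat F\in L^1$.
\end{proof}

\subsection{Case 1: $\Ric^X+\frac1nH^2\ge0$}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Suppose that $M$ is not parabolic. Then the Green potential $G$ of $b$ is smooth, positive and bounded, say by $K$, and $\Delta G=-b$. Let $\delta$ be so small that $\delta G<W$ on the support of $b$. By \eqref{kato} and \eqref{Wineq}, Lemma \ref{flux} applies to
\[
F=\min(W,\delta G),\qquad m=\delta\min(b,G).
\]
It gives
\[
\delta\int\min(b,G)\le C\int F^2\le CK\delta\int\min(W,K\delta),
\]
with $C$ independent of $\delta$. Since $W\in L^1$, the last integral tends to zero with $\delta$. Hence $\int\min(b,G)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigidity}]
By Theorem \ref{main}(1), there are compactly supported functions $\psi_j\to1$ with $\int|\nabla\psi_j|^2\to0$. Since $q\ge0$, stability and Fatou's lemma give $q\equiv0$. But $q$ is the sum of the nonnegative functions $a^2$ and $\Ric^X(\nu,\nu)+\frac1nH^2$, so both vanish. If $\Ric^X\ge0$, this forces $H=0$, $A\equiv0$ and $\Ric^X(\nu,\nu)\equiv0$.
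\end{proof}

\subsection{Case 2: $\Ric^X+\frac1nH^2>0$}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Since $X$ is closed, $q\ge q_0$ for a constant $q_0\in(0,1]$. Let $V(\delta)=|\{W>\delta\}|$, which is finite because $W\in L^1$. By \eqref{kato} and \eqref{Wineq}, Lemma \ref{flux} applies to
\[
F=\min(W,\delta),\qquad m=q_0W\one_{\{W\le\delta\}} .
\]
It gives
\[
q_0\int_{\{W\le\delta\}}W\le C\delta\int_{\{W\le\delta\}}W+C\delta^2V(\delta).
\]
For $\delta$ at most some $\delta_0>0$, the first term on the right can be absorbed. Then
\[
\frac\delta2\big(V(\delta/2)-V(\delta)\big)\le\int_{\{W\le\delta\}}W\le C\delta^2V(\delta),
\]
that is, $V(\delta/2)\le(1+C\delta)V(\delta)$. Since $W>0$ everywhere,
\[
|M|=\lim_{j\to\infty}V(2^{-j}\delta_0)\le V(\delta_0)\prod_{j\ge0}(1+C2^{-j}\delta_0)<\infty .
\]
A complete noncompact hypersurface of bounded mean curvature in a closed manifold has infinite volume \cite[Theorem 1]{Fre}. Hence $M$ is compact.
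\end{proof}

\begin{proof}[Proof of Corollary \ref{index}]
Finite index implies \eqref{semibounded}, so Theorem \ref{main}(2) gives compactness. By Barbosa--do Carmo--Eschenburg \cite{BdCE}, a closed CMC hypersurface of $\bS^{n+1}$ that is stable under volume preserving variations is a geodesic sphere.
\end{proof}

\appendix
\section{Examples}

The following examples show the role of the hypotheses.

(1) \emph{Theorem \ref{rigidity} fails for immersions.} Hardt--Simon \cite{HS} constructed a smooth complete nonflat area-minimizing hypersurface in $\bR^8$. Its projection to a flat torus $T^8$ is a complete two-sided stable minimal immersion that is not totally geodesic.

(2) \emph{Theorem \ref{main}(2) fails for immersions.} The universal cover of the Clifford torus in $\bS^3$ is complete and noncompact, and it has bounded curvature.

(3) \emph{Theorem \ref{rigidity} fails for noncompact $X$.} Hong--Wang \cite{HW4} constructed a complete metric of positive sectional curvature on $\bR^4$ that contains a complete embedded two-sided stable minimal hypersurface which is not totally geodesic.

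(4) \emph{Injectivity of the immersion is not enough in Theorem \ref{main}(1).} Let $n\ge3$. A hyperplane of $\bR^{n+1}$ through the origin that contains no nonzero integer vector injects into the flat torus $\bR^{n+1}/\mathbb Z^{n+1}$. It is stable and nonparabolic, and its gap function vanishes identically. The positivity of $W$ is the only place where our proof uses more than injectivity. We do not know whether Theorem \ref{rigidity} holds for injective immersions in all dimensions.

\begin{thebibliography}{99}

\bibitem{BdCE} J. L. Barbosa, M. do Carmo and J. Eschenburg, \emph{Stability of hypersurfaces of constant mean curvature in Riemannian manifolds}, Math. Z. 197 (1988), 123--138.

\bibitem{Bel} C. Bellettini, \emph{Extensions of Schoen--Simon--Yau and Schoen--Simon theorems via iteration \`a la De Giorgi}, Invent. Math. 240 (2025), 1--34.

\bibitem{CSZ} H.-D. Cao, Y. Shen and S. Zhu, \emph{The structure of stable minimal hypersurfaces in $\bR^{n+1}$}, Math. Res. Lett. 4 (1997), 637--644.

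\bibitem{CMR} G. Catino, P. Mastrolia and A. Roncoroni, \emph{Two rigidity results for stable minimal hypersurfaces}, Geom. Funct. Anal. 34 (2024), 1--18.

\bibitem{CLS} O. Chodosh, C. Li and D. Stryker, \emph{Complete stable minimal hypersurfaces in positively curved $4$-manifolds}, J. Eur. Math. Soc.; arXiv:2202.07708.

\bibitem{CM} T. H. Colding and W. P. Minicozzi II, \emph{The space of embedded minimal surfaces of fixed genus in a $3$-manifold IV; locally simply connected}, Ann. of Math. 160 (2004), 573--615.

\bibitem{FCS} D. Fischer-Colbrie and R. Schoen, \emph{The structure of complete stable minimal surfaces in $3$-manifolds of nonnegative scalar curvature}, Comm. Pure Appl. Math. 33 (1980), 199--211.

\bibitem{Fre} K. R. Frensel, \emph{Stable complete surfaces with constant mean curvature}, Bol. Soc. Brasil. Mat. 27 (1996), 129--144.

\bibitem{Gri} A. Grigor'yan, \emph{Analytic and geometric background of recurrence and non-explosion of the Brownian motion on Riemannian manifolds}, Bull. Amer. Math. Soc. 36 (1999), 135--249.

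\bibitem{HS} R. Hardt and L. Simon, \emph{Area minimizing hypersurfaces with isolated singularities}, J. Reine Angew. Math. 362 (1985), 102--129.

\bibitem{HLW} H. Hong, H. Li and G. Wang, \emph{The stable Bernstein theorem in $\bR^7$}, arXiv:2609.15720.

\bibitem{HW4} H. Hong and G. Wang, \emph{Stable minimal hypersurfaces in positively curved $4$-manifolds}, arXiv:2608.22261.

\bibitem{HW5} H. Hong and G. Wang, \emph{Stable minimal hypersurfaces in positively curved $5$-manifolds}, arXiv:2612.28876.

\bibitem{HY} H. Hong and Z. Yan, \emph{Rigidity of CMC hypersurfaces in $5$- and $6$-manifolds}, arXiv:2405.06867.

\bibitem{INS} S. Ilias, B. Nelli and M. Soret, \emph{On the entropies of hypersurfaces with bounded mean curvature}, Math. Ann. 364 (2016), 1095--1120.

\bibitem{MBO} B. Merriman, J. K. Bence and S. J. Osher, \emph{Motion of multiple junctions: a level set approach}, J. Comput. Phys. 112 (1994), 334--363.

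\bibitem{MS} J. H. Michael and L. M. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\bR^n$}, Comm. Pure Appl. Math. 26 (1973), 361--379.

\bibitem{NP} B. Nelli and C. Pontuale, \emph{Do Carmo's question in dimensions up to $11$}, arXiv:2612.33515.

\bibitem{Niu} G. Niu, \emph{On do Carmo's question: the properly embedded case}, arXiv:2611.08454.

\bibitem{SS} R. Schoen and L. Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. 34 (1981), 741--797.

\bibitem{SSY} R. Schoen, L. Simon and S.-T. Yau, \emph{Curvature estimates for minimal hypersurfaces}, Acta Math. 134 (1975), 275--288.

\bibitem{SY76} R. Schoen and S.-T. Yau, \emph{Harmonic maps and the topology of stable hypersurfaces and manifolds with non-negative Ricci curvature}, Comment. Math. Helv. 51 (1976), 333--341.

\bibitem{SY82} R. Schoen and S.-T. Yau, \emph{Complete three-dimensional manifolds with positive Ricci curvature and scalar curvature}, Seminar on Differential Geometry, Ann. of Math. Stud. 102 (1982), 209--228.

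\bibitem{Simons} J. Simons, \emph{Minimal varieties in Riemannian manifolds}, Ann. of Math. 88 (1968), 62--105.

\bibitem{Wang} Z. Wang, \emph{Finite index constant mean curvature hypersurfaces in space forms of dimension at most seven}, arXiv:2609.19120.

\end{thebibliography}

\end{document}
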